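\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\vr}{\varrho}
\newcommand{\AF}{\mathrm{AF}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
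\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Asymptotically flat instantons of large topology in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li and Sun found asymptotically flat gravitational instantons with arbitrary second Betti number in dimension 4. We extend this phenomenon to all higher dimensions.
\begin{itemize}
\item In every dimension $D\geq5$ and for every $n\geq 1$, we construct complete Ricci-flat metrics on a simply connected non-spin manifold with $b_2=2n$. They are asymptotic to a twisted product of $\R^{D-1}$ and a circle, with any sufficiently small twist in one plane.
\item In every odd dimension $D\geq5$, each flat model with totally irrational twist has Ricci-flat fillings with every $b_2\geq1$. For almost every twist the fillings can be chosen simply connected.
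\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a dimension $D\geq4$ and put $d=D-1$, $m=\lfloor d/2\rfloor$. For $\beta\in\R^m$ let $e^{2\pi i\beta}$ be the rotation of $\R^d\supset\C^m$ through the angles $2\pi\beta_1,\dots,2\pi\beta_m$. Consider the flat manifold
\[
\E_\beta=(\R\times\R^d)/\langle q_\beta\rangle,\qquad q_\beta(t,w)=(t+1,e^{2\pi i\beta}w).
\]
We call $\beta$ the \emph{twist} and write $r=|w|$. A complete $D$-manifold $(M,g)$ is $\AF_\beta$ if the complement of a compact set can be identified with the end of $\E_\beta$ so that
\begin{equation}\label{e:AF}
|\nabla^k(g-g_{\E_\beta})|\leq C_kr^{2-d-k}\qquad\text{for all }k\geq0.
\end{equation}
If $g$ is also Ricci-flat, we call it an \emph{$\AF_\beta$ instanton}. Its curvature is then square integrable.

For a long time the only known non-flat simply connected examples in dimension 4 were the Kerr and Chen--Teo metrics \cite{CT}. Li and Sun \cite[Theorem 1.1]{LS} proved that for all $n\geq1$ and $\beta\in(0,1)$ there is an $\AF_\beta$ instanton on a simply connected 4-manifold $X_n$ with $b_2=n$. Since then Teo \cite{Teo} has treated $n=3$ explicitly. Andersson, Dahl and Nilsson have shown that toric instantons are solitons \cite{ADN1} and have classified those with four fixed points \cite{ADN2}. For ALF ends see also \cite{KL,Jones}.

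All of this work depends on the reduction of the Einstein equation to a harmonic map, which needs a torus of rank $D-2$. A torus acting on $\E_\beta$ has rank at most $m+1$, so the reduction is unavailable once $D\geq6$. In these dimensions the only non-flat examples we know in the literature are the Riemannian Myers--Perry metrics \cite{MP} on $\R^2\times S^{D-2}$ and their finite quotients. They have $b_2=0$.

Our aim is to carry the Li--Sun family into every dimension. Put $p=D-4\geq 1$. Let $\mathfrak a,\mathfrak b$ be a basis of the integer lattice of $T^2$ and let $\mathfrak c=\mathfrak a+\mathfrak b$. Cut $[0,\infty)$ into $2n+2$ closed intervals and label them, starting from $0$, by
\begin{equation}\label{e:word}
\mathfrak a,\ \mathfrak b,\ \mathfrak a,\ \mathfrak b,\ \dots,\ \mathfrak a,\ \mathfrak c .
\end{equation}
The manifold $X_n^D$ is obtained from $[0,\infty)\times\R^{p+1}\times T^2$ by collapsing, over each point $(0,y)$, the subtorus generated by the labels of the intervals containing $|y|$. For $p=0$ the same recipe gives the manifold $X_{4n+1}$ of \cite{LS}.

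\begin{theorem}\label{t:main}
For each $D\geq5$ and $n\geq1$ there is a $\beta_0>0$ such that $X_n^D$ carries an $\AF_{(\beta,0,\dots,0)}$ instanton for every $\beta\in(0,\beta_0)$. The manifold $X_n^D$ is simply connected and non-spin, and $b_2(X_n^D)=2n$.
\end{theorem}

In odd dimensions we can also prescribe the flat model first and then let the topology grow.

\begin{theorem}\label{t:main2}
Let $D=2m+1\geq5$ and $n\geq1$.
\begin{enumerate}
\item For all $\beta$ in an open subset of full measure in $\R^m/\Z^m$, there is a simply connected $\AF_\beta$ instanton with $b_2=n$.
\item There is an $N_0=N_0(m,n)$ with the following property. If $c\cdot\beta\notin\Z$ for all $c\in\Z^m$ with $0<|c|\leq N_0$, then there is an $\AF_\beta$ instanton with $b_2=n$ and finite cyclic fundamental group.
\end{enumerate}
\end{theorem}

We add three comments.

\medskip
(1). Together with \cite{LS}, Theorem \ref{t:main} shows that asymptotically flat instantons have infinitely many homotopy types in every dimension $D\geq4$. So the Riemannian analogue of black hole uniqueness fails in all these dimensions. The metrics of Theorem \ref{t:main} have holonomy $SO(D)$. Indeed, a non-flat simply connected product cannot have curvature tending to zero at infinity, and the other Ricci-flat holonomy groups on Berger's list force a spin structure.

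\medskip
(2). If $1,\beta_1,\dots,\beta_m$ are linearly independent over $\mathbb Q$, then Theorem \ref{t:main2}(2) applies to all $n$ at once. Thus in odd dimensions a fixed asymptotic model does not bound the topology, as Li and Sun showed in dimension 4.

\medskip
(3). We do not obtain the full range of twists that is known in dimension 4. The number $\beta_0$ depends on $n$, and Theorem \ref{t:main2} omits resonant twists. In even dimensions $D\geq6$ we do not prove that a single model has infinitely many fillings. See Section \ref{s:discussion}.

\medskip
Both theorems are proved by gluing. Dowker, Gauntlett, Gibbons and Horowitz \cite{DGGH} interpreted the Myers--Perry metric as a $p$-sphere of Taub--NUT cores, held open by the twist, which acts as a magnetic field. For Theorem \ref{t:main} we place $n$ concentric $p$-spheres of 4-dimensional Schwarzschild cores just inside such a sphere. Each of them tends to shrink, and is held up by the attraction of the spheres outside it. The balance of these forces is the critical point equation of a convex function.

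The choice of cores is motivated by the limit $\beta\to0$ of the metrics on $X_n$, found in \cite[Section 8]{LS}, where a gluing construction is also suggested. The picture of thin curved branes is that of the blackfold heuristic \cite{EHNO}. The analysis follows the pattern of Foscolo's gluing into collapsing circle bundles \cite{Fos} and of Biquard's treatment of obstructions \cite{Biq}.

For Theorem \ref{t:main2} we divide an instanton by a large cyclic group. This creates a short closed geodesic, which we replace by a Schwarzschild metric, in the spirit of Anderson's Dehn filling \cite{And}. Equidistribution then tells us which twists occur.

Section \ref{s:perturb} sets up the perturbation theory, and Section \ref{s:models} finds the kernels on the model spaces. The two constructions occupy Sections \ref{s:shells} and \ref{s:surgery}. The theorems are proved in Section \ref{s:app}.

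\medskip
\noindent{\bf Notations and Conventions}
\begin{itemize}
\item $L$ is the Lichnerowicz Laplacian, $\delta^*\omega$ is the symmetric part of $\nabla\omega$, and $\cB h=-\diver h+\frac12d\tr h$. The derivative of the Ricci tensor is $\Ric'$. We use \cite[Chapter 1]{Besse}
\begin{equation}\label{e:bianchi}
\Ric'=\tfrac12L-\delta^*\cB,\qquad 2\cB\delta^*=\nabla^*\nabla-\Ric,\qquad \cB\Ric=0 .
\end{equation}
\item For a tensor $h$, writing $h=O(f)$ means $|\nabla^kh|\leq C_kf\vr^{-k}$ for all $k$. Here $\vr$ is the weight function in use, which is $r$ near infinity. Constants never depend on the small parameters.
\item $\chi$ is a fixed nonincreasing cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\item Products of 1-forms are symmetric, and $\sigma$ is the metric of a unit sphere.
\end{itemize}

\section{Perturbation theory}\label{s:perturb}

\subsection{Weighted spaces}

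\begin{lemma}\label{l:flat}
\begin{enumerate}
\item Let $d\geq3$ and let $f$ be smooth on $\{r\geq1\}\subset\R^d$. Suppose $|f|/r\to0$ and $|\Delta f|\leq Cr^{-2-a}$, where $0<a\neq d-2$. Then $|f-c|\leq C'r^{-\min(a,d-2)}$ for a constant $c$.
\item Let $S$ be a compact submanifold of codimension at least $3$. A solution of $Lh=0$ or $\Delta h=0$ off $S$ with $|h|\leq C\dist(\cdot,S)^{-1/4}$ extends smoothly across $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Extend $f$ to $\R^d$ and subtract the Newtonian potential of $\Delta f$, which has the stated decay. What remains is harmonic and sublinear, hence constant.

(2) Cutting off a test section at distance $s$ from $S$ produces an error at most $Cs^{3/4}$. So $h$ is a distributional solution.
\end{proof}

\begin{definition}
A \emph{weighted manifold} is a triple $(M,g,\vr)$, with a compact group $G$ preserving $g$ and the positive function $\vr$, such that:
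\begin{itemize}
\item A constant multiple of $g$ is $\AF_\beta$ for some $\beta$, and $\Ric(g)$ has compact support.
\item Near infinity $\vr$ is a multiple of $r$, and $G$ acts by isometries of $\E_\beta$ that include all translations in $t$.
\item $|\nabla^k\vr|\leq C_k\vr^{1-k}$ and $|\nabla^k\Rm|\leq C_k\vr^{-2-k}$ for all $k$.
\end{itemize}
\end{definition}

For $x\in M$, pull a tensor back by $\exp_x$ to the ball of radius $c\vr(x)$, with $c$ small and fixed. Let $|h|_{k,x}$ be its scale invariant $C^{k,1/2}$ norm there. The pulled back metrics are uniformly controlled, so Schauder estimates hold uniformly, even if $M$ is collapsed. We let $\cX$ and $\cY$ be the spaces of $G$-invariant symmetric 2-tensors with finite norms
\[
\|h\|_{\cX}=\sup_x\vr(x)^{1/4}|h|_{2,x},\qquad \|h\|_{\cY}=\sup_x\vr(x)^{9/4}|h|_{0,x}.
\]
We also put $|h|_*=\sup\vr^{1/4}|h|$. On the end, the components of an invariant tensor in the coordinates $(t,w)$ depend only on $w$.

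\begin{lemma}\label{l:index}
$L:\cX\to\cY$ is Fredholm of index zero.
\end{lemma}
\begin{proof}
Near infinity $-\Delta\vr^{-1/4}\geq c\vr^{-9/4}$. So there is an invariant compactly supported function $f\geq0$ with $(-\Delta+f)\vr^{-1/4}\geq c\vr^{-9/4}$ on all of $M$. Put $P=\nabla^*\nabla+f$. Kato's inequality and the maximum principle give $|h|_*\leq C\|Ph\|_{\cY}$, both on $\cX$ and for the Dirichlet problems on an invariant exhaustion. Hence $P:\cX\to\cY$ is an isomorphism. The difference $L-P$ is an endomorphism that is $O(r^{-d})$, so it is compact.
\end{proof}

\subsection{The nonlinear equation}

The next statement allows a finite rank term $\Pi$, which will absorb approximate kernels.

\begin{proposition}\label{p:perturb}
Let $(M,g,\vr)$ be a weighted manifold. Let $\Pi:\cX\to\cY$ have finite rank, with $\Pi h=O(|h|_*\vr^{-9/4})$. Suppose that
\begin{equation}\label{e:linear}
|h|_*\leq C\|(L+\Pi)h\|_{\cY}\qquad\text{for all }h\in\cX,
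\end{equation}
and that $\Ric(g)=O(\eta\vr^{-9/4})$. If $\eta(\inf\vr)^{-1/4}$ is small enough, in terms of the constants above, then the equation
\begin{equation}\label{e:gauged}
\Ric(g+h)+\delta^*_{g+h}\cB_gh+\tfrac12\Pi h=0
\end{equation}
has a unique solution in a ball $\|h\|_{\cX}\leq C'\eta$, and $h=O(\eta\vr^{-1/4})$.

If $\Pi h=0$, then a multiple of $g+h$ is an $\AF_\beta$ instanton. If $\Pi=0$, then moreover $L_{g+h}$ is injective on $\cX$.
\end{proposition}
\begin{proof}
By \eqref{e:linear}, Schauder estimates and Lemma \ref{l:index}, $L+\Pi$ has a uniformly bounded inverse. By \eqref{e:bianchi}, equation \eqref{e:gauged} reads
\begin{equation}\label{e:expand}
\Ric(g)+\tfrac12(L+\Pi)h+\mathcal R(h)=0,
\end{equation}
where $\mathcal R$ vanishes to second order at $h=0$. In particular
\[
\|\mathcal R(h)-\mathcal R(h')\|_{\cY}\leq C(\inf\vr)^{-1/4}(\|h\|_{\cX}+\|h'\|_{\cX})\|h-h'\|_{\cX}.
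\]
The contraction principle gives $h$, and Schauder estimates bound its derivatives. The operator $L_{g+h}-L_g:\cX\to\cY$ has norm at most $C\eta(\inf\vr)^{-1/4}$. This gives the last assertion.

Suppose $\Pi h=0$ and put $\omega=\cB_gh$. We argue as in \cite{FLW}, working with the metric $g+h$. We have $\Ric=-\delta^*\omega$, so \eqref{e:bianchi} gives $\nabla^*\nabla\omega=\Ric(\omega)$. Therefore
\[
\Delta|\omega|^2=2|\nabla\omega|^2+\langle\omega,d|\omega|^2\rangle .
\]
Since $\omega\to0$ at infinity, the maximum principle gives $\omega=0$. Thus $g+h$ is Ricci-flat.

Finally, suppose $h=O(r^{-a})$ with $a<d-2$. By \eqref{e:expand}, the Euclidean Laplacian of each component of $h$ is $O(r^{-2-2a})$. Finitely many applications of Lemma \ref{l:flat}(1) and Schauder estimates give $h=O(r^{2-d})$.
\end{proof}

\subsection{Blow-up limits}\label{ss:blowup}

We always verify \eqref{e:linear} by contradiction. If it fails along a sequence, there are $h_i$ with $|h_i|_*=1$ and $\|(L+\Pi)h_i\|_{\cY}\to0$, and points $x_i$ at which $\vr^{1/4}|h_i|\geq\frac12$. Rescale so that $\vr(x_i)=|h_i|(x_i)=1$. After unwrapping short circles, a subsequence converges in $C^2_{loc}$ to a nonzero solution $h$ of a limiting equation, with $|h|\leq C\vr^{-1/4}$.

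We call such a limit \emph{flat} if the following hold:
\begin{itemize}
\item the space is the Euclidean $\R^{D-k}\times(\R^k\setminus S)$, where $S$ is a nonempty compact submanifold of codimension at least $3$;
\item $\vr$ is comparable to $\dist(\cdot,S)$;
\item the components of $h$ are harmonic functions on $\R^k\setminus S$.
\end{itemize}
Flat limits cannot occur. By Lemma \ref{l:flat}(2) the components would be entire harmonic functions tending to zero.

\section{Model spaces}\label{s:models}

\subsection{The Schwarzschild metric}

For $d\geq3$ the Schwarzschild metric on $\R^2\times S^{d-1}$ is
\[
g=N^2dt^2+\gamma,\qquad N=\frac{1-\psi}{1+\psi},\qquad \gamma=(1+\psi)^{\frac4{d-2}}|dw|^2,\qquad \psi=(r_h/r)^{d-2},
\]
where $r\geq r_h$. We choose $r_h$ so that $t$ has period $1$. Then $g$ is an $\AF_0$ instanton.

The next result is a form of the perturbative uniqueness theorem of Ishibashi and Kodama \cite{IK,Kod}. We give a direct proof in Israel's coordinates \cite{Isr}.

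\begin{proposition}\label{p:Sch}
Let $H\subset SO(d)$ be a closed subgroup. The space of $S^1\times H$-invariant solutions of $Lh=0$ with $|h|\leq Cr^{-1/4}$ has dimension at most $\dim(\R^d)^H$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:flat}(1), $h=O(r^{2-d})$. By \eqref{e:bianchi}, $\nabla^*\nabla\cB h=\cB Lh=0$. The maximum principle gives $\cB h=0$, and hence $\Ric'h=0$. We first show that $h=\cL_Zg$ for a smooth $S^1$-invariant vector field $Z$. The parts of $h$ that are odd and even under $t\mapsto-t$ can be treated separately.

\medskip\noindent{\bf Step 1.} The odd part is $2N^2dt\,\alpha$, where $\alpha$ is a smooth 1-form on $[r_h,\infty)\times S^{d-1}$. The equation is $\diver_\gamma(N^3d\alpha)=0$. Pair it with $\alpha$ and integrate. The boundary terms vanish, because $N=0$ at $r=r_h$ and $\alpha=O(r^{2-d})$. So $\alpha=df$, and this part equals $\cL_{f\p_t}g$.

\medskip\noindent{\bf Step 2.} Now let $h$ be even, with $h(\p_t,\p_t)=2N\dot N$. Use $N\in[0,1)$ as the radial coordinate. Then
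\[
\gamma=W^{-2}dN^2+\mathsf r^2\sigma,\qquad W=\mathrm{const}\cdot(1-N^2)^{\frac{d-1}{d-2}},
\]
where $\mathsf r$ is the area radius. Let $Z=-\dot N\p_N+Z^\top$. Here $Z^\top$ is tangent to the spheres, vanishes at $N=0$, and solves the ordinary differential equation in $N$ that removes the mixed terms from $h+\cL_Zg$. Since $N$ is a polar radius on $\R^2$, parity in $N$ shows that $Z$ is smooth. We obtain
\[
h+\cL_Zg=-2\nu W^{-2}dN^2+\mathsf r^2\kappa,
\]
where $\kappa(N)$ is a tensor on $S^{d-1}$. Smoothness at the origin of $\R^2$ forces $\nu=0$ at $N=0$. Since $\dot N/W=O(r)$, the function $\nu$ is bounded.

Consider any metric $N^2dt^2+W^{-2}dN^2+\sigma_N$, with shape operator $K=\frac12W\sigma_N^{-1}\p_N\sigma_N$. Ricci-flatness says $\Delta_\gamma N=0$ and $N\Ric_\gamma=\nabla^2N$. In terms of the geometry of $\sigma_N$, this becomes
\begin{align}
\tr K&=-\p_NW,\label{e:I1}\\
W\p_N^2W-N^{-1}W\p_NW-|K|^2&=W\Delta W^{-1},\label{e:I2}\\
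\diver K-d\tr K&=N^{-1}dW,\label{e:I3}\\
W\p_NK+(\tr K+N^{-1}W)K+W\nabla^2W^{-1}&=\Ric_{\sigma_N}.\label{e:I4}
\end{align}
The variation of $W$ is $\nu W$. The background $K$ is a multiple of the identity, so $|K|^2=(\p_NW)^2/(d-1)$ to first order. Hence \eqref{e:I2} linearizes to
\[
\p_N^2\nu-\Big(\frac1N+\frac{4N}{1-N^2}\Big)\p_N\nu+\frac{\Delta_\sigma\nu}{W^2\mathsf r^2}=0 .
\]
The function $N^2/(1-N^2)$ is a positive solution that tends to infinity as $N\to1$. By the maximum principle, $|\nu|$ lies below every positive multiple of it. So $\nu=0$.

The variation of $K$ is now $\frac12W\p_N\kappa$. By \eqref{e:I1} and \eqref{e:I3}, $\p_N\kappa$ is transverse and trace-free (TT). So
\[
\kappa=\kappa_1(N)+\cL_X\sigma+f\sigma,
\]
with $\kappa_1$ TT and with $X$ and $f$ independent of $N$. Equation \eqref{e:I4} linearizes to
\[
\mathsf r^2W^2N^{-1}\p_N(N\p_N\kappa_1)=2\mathcal E\kappa,\qquad \mathcal E=\Ric'_\sigma-(d-2).
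\]
We have $\mathcal E\cL_X\sigma=0$ and $2\mathcal E\kappa_1=(\nabla^*\nabla+2)\kappa_1$. The tensor $\mathcal E(f\sigma)$ is orthogonal to all TT tensors, and its trace is $-(d-2)(\Delta f+(d-1)f)$.

The TT part of the equation shows that $N\p_N\|\kappa_1\|^2_{L^2}$ is nondecreasing. It vanishes at $N=0$, so $\|\kappa_1\|_{L^2}$ is nondecreasing too. But $\kappa_1$ is the TT part of the restriction of $\mathsf r^{-2}h$ to the sphere, which tends to zero at infinity. So $\kappa_1=0$. The remaining part gives $\Delta f=-(d-1)f$, and so $f\sigma=-\nabla^2f$. Thus $h$ is a Lie derivative of $g$.

\medskip\noindent{\bf Step 3.} Write $h=\cL_Zg$. Then $\nabla^2Z$ is linear in $\nabla h$ and $\Rm\otimes Z$, where $\nabla h=O(r^{-2})$ and $\Rm=O(r^{-3})$. Gronwall's inequality along rays shows that $\nabla Z$ is bounded. So in Cartesian components $|\p^2Z|\leq Cr^{-2}$, and $\p Z$ converges at infinity at the rate $r^{-1}$.

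Since $h\to0$ and $\p_tZ=0$, the limit lies in $\mathfrak{so}(d)$. After subtracting the corresponding Killing field we have $|Z|\leq C\log r$. Also $\cB h=0$ gives $\nabla^*\nabla Z=0$. So the Euclidean Laplacian of $Z$ is bounded by $Cr^{-3}\log r$, and $Z$ has a limit at infinity by Lemma \ref{l:flat}(1).

Subtract a multiple of $\p_t$ and average over $H$. The limit then lies in $(\R^d)^H$. By the maximum principle, a solution of $\nabla^*\nabla Z=0$ is determined by its limit. This proves the bound.
\end{proof}

\subsection{The four-dimensional cores}\label{ss:cores}

Let $\xi=(x,z)\in\C\times\R$. Fix $\eps,c>0$, and put $v=\eps/(2|\xi|)$ and $V=c+v$. We use two Ricci-flat 4-manifolds, each with a circle action of period $2\pi\eps$ and a harmonic function $u$.
\begin{itemize}
\item The \emph{Taub--NUT core} has metric $V^{-1}\theta^2+V|d\xi|^2$, where $\theta$ is a connection with $d\theta=-*dv$. Here $u=z$.
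\item The \emph{Schwarzschild core} has metric
\[
c^{-1}\Big(\frac{1-\psi}{1+\psi}\Big)^2dt^2+c(1+\psi)^4|d\xi|^2,\qquad \psi=\frac{\eps}{8c|\xi|}\leq 1 .
\]
It equals $V^{-1}dt^2+V|d\xi|^2+O(\eps^2|\xi|^{-2})$. Here $u=(1+\psi^2)z$.
\end{itemize}
The circle action and the rotation of $x$ generate a 2-torus. In both cases $\nabla^2u=O(\eps(\eps+|\xi|)^{-2})$. Also $L\nabla^2u=0$ by \eqref{e:bianchi}, since $\nabla^2u$ is a Lie derivative of the metric and $\cB\nabla^2u=0$.

\begin{proposition}\label{p:core}
On either core, every $T^2$-invariant solution of $Lh=0$ that is bounded by $C|\xi|^{-1/4}$ near infinity is a multiple of $\nabla^2u$.
\end{proposition}
\begin{proof}
For Schwarzschild this is Proposition \ref{p:Sch} with $H=SO(2)$.

For Taub--NUT, apply Lemma \ref{l:flat}(1) to the components in the coframe $(\theta,d\xi)$. This gives $h=O(|\xi|^{-1})$. The trace of $h$ is harmonic, so it vanishes. Use the three parallel self-dual forms to identify $h$ with a triple of anti-self-dual forms. They are invariant under the circle, and $L$ acts on them as the Hodge Laplacian. Integration by parts shows that they are closed.

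A closed circle-invariant anti-self-dual form has the shape $df\wedge\theta+V*df$, with $f$ smooth on $\R^4$ and $\Delta_{\R^3}(Vf)=0$ for $\xi\neq0$. Here $f$ grows at most logarithmically. So $Vf$ is a linear combination of $1$ and $v$, and these forms make up a line. The circle-invariant kernel is therefore a copy of $\R^3$. The rotation of $x$ acts on it in the standard way and fixes only a line.
\end{proof}

\section{Chains of thin shells}\label{s:shells}

\subsection{The approximate metrics}

Write $\R^d=\C\times\R^{p+1}$, with coordinates $x=\rho e^{i\phi}$ and $y$. Put
\[
R=|y|,\qquad z=R-1,\qquad \xi=(x,z),\qquad \mu=\rho^2d\phi,\qquad \Sigma=\{\xi=0\}\cong S^p .
\]
The parameters are $b>0$ and $l=(l_1,\dots,l_n)\in\R^n_+$, ranging over a compact set $\mathcal P$. The twist $\beta$ is small, and we set $\eps=\beta/b$. For $t\in\R/2\pi\eps\Z$, the metric
\[
g_b=dt^2+|dx+ibx\,dt|^2+|dy|^2=dt^2+|d\xi|^2+R^2\sigma+2b\mu\,dt+b^2\rho^2dt^2
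\]
is a multiple of that of $\E_{(\beta,0,\dots,0)}$, via $w=(e^{ibt}x,y)$. The symmetry group is $G=T^2\times O(p+1)$, where $T^2$ translates $t$ and $\phi$.

For $0\leq j\leq n$ define
\[
\zeta_j=-(l_1+\dots+l_j),\qquad P_j=(0,\sqrt\eps\,\zeta_j)\in\C\times\R,\qquad r_j=|\xi-P_j|,\qquad v_j=\frac\eps{2r_j}.
\]
In particular $P_0=0$. Fix a smooth invariant function $\mathsf a$ on $\R^d\setminus\Sigma$ such that:
\begin{itemize}
\item $\mathsf a=\frac12(1-z/r_0)$ for $r_0\leq\frac14$, and $\mathsf a=0$ near infinity;
\item on the axis $x=0$, we have $\mathsf a=0$ for $z>0$ and $\mathsf a=1$ for $z<0$.
\end{itemize}
Then $\theta=dt+\eps\mathsf a\,d\phi$ is a connection on a circle bundle over $\R^d\setminus\Sigma$. The fibre coordinate is $t$ near the outer part of the axis, and $t'=t+\eps\phi$ near the inner part. For $r_0\leq\frac14$ we have $d\theta=-*dv_0$. Put
\[
V=1+\chi(4r_0)\sum_jv_j,\qquad g^{out}=V^{-1}\theta^2+V|d\xi|^2+R^2\sigma+2bV^{-1}\mu\,\theta+b^2\rho^2\theta^2 .
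\]
This is positive definite because $V\geq1$, and it equals $g_b$ near infinity.

At $P_0$ we place a Taub--NUT core, and at $P_1,\dots,P_n$ we place Schwarzschild cores. Their constants are
\[
c_j=1+\sum_{i\neq j}v_i(P_j)=1+O(\sqrt\eps).
\]
Put $V_j=c_j+v_j$ and $R_j=1+\sqrt\eps\,\zeta_j$. Put $\theta_0=\theta$, and $\theta_j=dt'$ for $j\geq1$. Let $g_j$ be the product of the $j$-th core with the $p$-sphere of radius $R_j$. Then
\[
g_j=\bar g_j+\tau_j,\qquad \bar g_j=V_j^{-1}\theta_j^2+V_j|d\xi|^2+R_j^2\sigma,\qquad \tau_j=O(\eps^2r_j^{-2}).
\]
Fix $s>0$ with $l_i\geq10s$ on $\mathcal P$, and define
\[
\tilde g=\begin{cases}
g_j+\big(1-\chi(r_j/\eps)\big)(g^{out}-\bar g_j)&\text{if }r_j\leq s\sqrt\eps,\\[2pt]
g^{out}+\sum_j\chi\big(r_j/(s\sqrt\eps)\big)\tau_j&\text{elsewhere}.
\end{cases}
\]
The stabilizers in $T^2$ are generated by $\mathfrak c=\p_\phi$ on the outer axis, by $\mathfrak a=\p_\phi-\eps\p_t$ on the inner axis, and by $\mathfrak b=\eps\p_t$ on the $n$ Schwarzschild horizons. This is the pattern \eqref{e:word}, so $\tilde g$ is a smooth metric on $X_n^D$.

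Choose an invariant weight $\vr$ that is comparable to $\eps+\min_jr_j$ for $r_0\leq1$ and equal to $|w|$ near infinity. We obtain weighted manifolds with uniform constants.

\begin{lemma}\label{l:error}
We have $\tilde g-g_j=O(\vr)$ for $r_j\leq s\sqrt\eps$. Moreover $\Ric(\tilde g)=O(\eps\vr^{-2})$, and it is supported in $\{\vr\leq C\}$.
\end{lemma}
\begin{proof}
For $\eps\leq r_j\leq s\sqrt\eps$, each of $V-V_j$, $\theta-\theta_j$, $\mu$ and $R-R_j$ is $O(r_j)$. This gives the first claim. Since $\Ric(g_j)=O(1)$, it also gives the second claim for $r_j\leq2\eps$. For $r_0\geq\frac18$ we have $\tilde g=g_b+O(\eps)$ in local trivializations, with equality near infinity. So the second claim holds there too.

In the remaining region we work on a ball of radius comparable to $\vr$. Choose a local fibre coordinate $t$ adapted to the connection, and normal coordinates $y'$ on the sphere factor. Put $e=dt^2+|d\xi|^2+|dy'|^2$. The operator $\Ric'_e$ annihilates:
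\begin{itemize}
\item $f(|d\xi|^2-dt^2)$, for every harmonic function $f$ on a domain in $\R^3$;
\item $dt\,\alpha$, for every 1-form $\alpha$ on such a domain with $d*d\alpha=0$;
\item every tensor with affine coefficients.
\end{itemize}

If $2\eps\leq r_j\leq s\sqrt\eps$, then $g_j=e+O(\eps/\vr+\sqrt\eps)$ and $\tilde g=g_j+h_1+O(\eps)$, where
\[
h_1=(V-V_j)(|d\xi|^2-dt^2)+2dt\,(\theta-\theta_j+b\mu)+2(R-R_j)|dy'|^2=O(\vr).
\]
Since $\Ric'_eh_1=0$, Taylor expansion at $g_j$ gives
\[
\vr^2\Ric(\tilde g)=O\big(\vr^2+\vr(\eps/\vr+\sqrt\eps)+\eps\big)=O(\eps).
\]

If $r_j\geq s\sqrt\eps$ for all $j$ and $r_0\leq\frac18$, then $g_b=e+O(\vr)$ and $\tilde g=g_b+h_2+O(\eps)$, where
\[
h_2=(V-1)(|d\xi|^2-dt^2)+2dt\,(\theta-dt)=O(\eps/\vr).
\]
Since $\Ric'_eh_2=0$ and $g_b$ is flat, we get $\vr^2\Ric(\tilde g)=O(\eps+\eps^2/\vr^2)=O(\eps)$.
\end{proof}

\subsection{Solving modulo translations}

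Let $\langle\cdot,\cdot\rangle$ be the $L^2$ product of $\tilde g$, with the volume form divided by $2\pi\eps|S^p|$. On $\{\eps\leq r_j\leq s\sqrt\eps\}$ this measure is comparable to Lebesgue measure in $\xi$. The set $\{r_j\leq\eps\}$ has measure at most $C\eps^3$.

Let $u_j$ be the harmonic function of the $j$-th core, and let $\nabla_j^2u_j$ be its Hessian for $g_j$. Define
\[
k_j=\chi(r_j/\eps)\nabla_j^2u_j,\qquad \Pi h=\eps^{-2}\sum_{j=0}^n\frac{\langle h,k_j\rangle}{\langle k_j,k_j\rangle}k_j .
\]
Then $\Pi h=O(|h|_*\vr^{-9/4})$.

\begin{lemma}\label{l:shelllinear}
The estimate \eqref{e:linear} holds uniformly on $\mathcal P$ for all small $\beta$.
\end{lemma}
\begin{proof}
We follow Section \ref{ss:blowup}. After passing to a subsequence there are four cases.
\begin{itemize}
\item If $\vr(x_i)\to\infty$, the limit is flat, with $k=d$ and $S=\{0\}$.
\item If $\vr(x_i)$ has a positive finite limit, the limiting metric is $g_b$. In the coordinates $(t,w)$ the limit is flat, with $k=d$ and $S=\Sigma$.
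\item If $\vr(x_i)\to0$ and $\vr(x_i)/\eps_i\to\infty$, the limit is flat, with $k=3$ and $S$ finite.
\item If $\vr(x_i)/\eps_i$ is bounded, the limit is $Y\times\R^p$, where $Y$ is a core.
\end{itemize}
Only the last case needs an argument. By $O(p+1)$-invariance, $h=h_Y+f|dy'|^2$, where $h_Y$ and $f$ live on $Y$. The function $f$ is harmonic and decays, so $f=0$.

Let $k$ be the limit of the rescaled $k_j$. Then $Lh_Y+\lambda k=0$, where $\lambda$ is a positive multiple of $\langle h_Y,k\rangle$. Pair this equation with $\nabla^2u$. The boundary terms at infinity vanish, and $\langle k,\nabla^2u\rangle>0$. So $\lambda=0$. By Proposition \ref{p:core}, $h_Y$ is a multiple of $\nabla^2u$. Since $\langle h_Y,k\rangle=0$, it vanishes.
\end{proof}

By Lemmas \ref{l:error} and \ref{l:shelllinear}, Proposition \ref{p:perturb} applies with $\eta=\eps$. We obtain a solution of \eqref{e:gauged} with
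\begin{equation}\label{e:hbound}
h=O(\eps\vr^{-1/4}).
\end{equation}
For fixed $\beta$ this solution depends continuously on $(b,l)$. To see this, transport the metrics $\tilde g$ to one manifold by a continuous family of equivariant diffeomorphisms that are homotheties near infinity. Then $h$ is the fixed point of a continuous family of uniform contractions.

\subsection{The forces}

For $0\leq j\leq n$ define
\begin{equation}\label{e:force}
f_j(b,l)=\sum_{i\neq j}\frac{\sgn(\zeta_i-\zeta_j)}{2(\zeta_i-\zeta_j)^2}-p+2b\,\delta_{j0}.
\end{equation}
The three terms represent attraction, tension and the magnetic force. Put
\[
r_*=\eps^{3/4},\qquad \chi_j=\chi(r_j/r_*),\qquad \hat k_j=\chi_j\nabla_j^2u_j,\qquad F_j=-\frac1{2\pi\eps}\langle\Pi h,\hat k_j\rangle .
\]
Since $\langle k_j,\hat k_j\rangle>0$, the vanishing of $F_0,\dots,F_n$ implies $\Pi h=0$.

\begin{proposition}\label{p:force}
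We have $|F_j-f_j|\leq C\eps^{1/16}$ on $\mathcal P$.
\end{proposition}
\begin{proof}
We pair \eqref{e:expand} with $\hat k_j$ and estimate each term.

\medskip\noindent{\bf Step 1.} We have $L_{g_j}\nabla_j^2u_j=0$ and $\tilde g-g_j=O(\vr)$. Hence $|L\hat k_j|\leq C\eps\vr^{-3}$, except on the annulus $\mathcal A=\{r_*\leq r_j\leq2r_*\}$, where $|L\hat k_j|\leq C\eps r_*^{-4}$. Also $|\mathcal R(h)|\leq C\eps^2\vr^{-5/2}$ by \eqref{e:hbound}. Therefore
\[
|\langle Lh,\hat k_j\rangle|=|\langle h,L\hat k_j\rangle|\leq C(\eps^{7/4}+\eps^2r_*^{-5/4})\leq C\eps^{17/16},\qquad |\langle\mathcal R(h),\hat k_j\rangle|\leq C\eps^{3/2}.
\]
It remains to prove that
\begin{equation}\label{e:flux}
|\langle\Ric(\tilde g),\hat k_j\rangle-\pi\eps f_j|\leq C\eps^{5/4}.
\end{equation}

\medskip\noindent{\bf Step 2.} Let $E(g)$ denote the Einstein tensor of a metric $g$. On the support of $\chi_j$, the Hessian of $u_j$ for $\tilde g$ is $\nabla_j^2u_j+O(1)$, and its trace is $O(1)$. Now use Lemma \ref{l:error} and $\diver E(\tilde g)=0$. Up to an error at most $C\eps r_*$, we find that $\langle\Ric(\tilde g),\hat k_j\rangle$ equals
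\begin{equation}\label{e:byparts}
\langle E(\tilde g),\chi_j\nabla^2u_j\rangle=-\int_{\mathcal A}E(\tilde g)(\nabla u_j,\nabla\chi_j),
\end{equation}
where all derivatives are taken with respect to $\tilde g$.

\medskip\noindent{\bf Step 3.} We compute $E(\tilde g)$ on $\mathcal A$. Put
\[
\bar g=V^{-1}(\theta+b\mu)^2+V|d\xi|^2+R^2\sigma,\qquad U=-v_0+2bz,
\]
so that $d(\theta+b\mu)=*dU$. For functions on $\R^3$ write $\cT(f,f')=2\,df\,df'-(\nabla f\cdot\nabla f')|d\xi|^2$.

We claim that on horizontal lifts of vectors in $\R^3$,
\begin{equation}\label{e:KK}
E(\bar g)=-\frac{\cT(V,V)-\cT(U,U)}{4V^2}+\frac{p}{2RV}\cT(V,z)+O(1).
\end{equation}
The first term is the Kaluza--Klein formula for the 4-dimensional factor, over the flat base $|d\xi|^2$. On that factor $R$ is harmonic, and its horizontal Hessian is $-\cT(V,z)/(2V)$. The sphere contributes $-p\nabla^2R/R$ and a bounded multiple of the metric. This proves \eqref{e:KK}. The same formula holds for $\bar g_j$ without the second term. In it $V$ is replaced by $V_j$, and $U$ by $-v_0$ if $j=0$ and by $0$ otherwise.

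On $\mathcal A$ we have
\[
\tilde g=\bar g+\tau_j+O(r_*^2),\qquad \bar g-\bar g_j=O(r_*),\qquad \tau_j=O(\eps^2r_*^{-2}),\qquad E(\bar g_j+\tau_j)=O(1).
\]
Since $\eps^2r_*^{-3}=\eps^{-1/4}$, taking a second difference gives
\[
E(\tilde g)=E(\bar g)-E(\bar g_j)+O(\eps^{-1/4}).
\]
We have $E(\bar g_j)=O(\eps^2r_*^{-4})$. So the $O(r_*)$ difference between the two horizontal distributions also contributes $O(\eps^{-1/4})$.

In this difference the terms quadratic in $v_j$ cancel up to $O(\eps^{-1/4})$. The terms not involving $v_j$ are $O(1)$. In the terms linear in $v_j$ we use $V=1+O(\eps^{1/4})$, $R=1+O(\sqrt\eps)$ and
\[
d(V-V_j)=\sum_{i\neq j}\frac{\sgn(\zeta_i-\zeta_j)}{2(\zeta_i-\zeta_j)^2}\,dz+O(\eps^{1/4}).
\]
The form $\cT(U,U)$ contains a term linear in $v_j$ only if $j=0$, and this term is $-4b\,\cT(v_0,z)$. Altogether, on horizontal vectors,
\[
E(\tilde g)=-\tfrac12f_j\,\cT(v_j,z)+O(\eps^{-1/4}).
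\]

\medskip\noindent{\bf Step 4.} We have $\cT(v_j,z)(\p_z,\p_{r_j})=\p_{r_j}v_j=-\eps/(2r_j^2)$. On $\mathcal A$, the vectors $\nabla u_j$, $\nabla r_j$ and the measure agree with $\p_z$, $\p_{r_j}$ and Lebesgue measure up to relative errors $O(\eps^{1/4})$. So, up to an error at most $C\eps^{5/4}$, the integral \eqref{e:byparts} equals
\[
-\int_{r_*}^{2r_*}\frac{\eps f_j}{4r_j^2}\,\frac{d\chi_j}{dr_j}\,4\pi r_j^2\,dr_j=\pi\eps f_j .
\]
This proves \eqref{e:flux}.
\end{proof}

\section{Surgery along short geodesics}\label{s:surgery}

In this section $D=2m+1\geq5$. In the coordinates $s=t\bmod1$ and $z=e^{-2\pi i\beta t}w$, the model $\E_\beta$ is $S^1\times\C^m$ with the metric $ds^2+|dz+2\pi i\beta z\,ds|^2$. It carries the standard action of $T=T^{m+1}$. Let $e_0,e_1,\dots,e_m$ be the standard basis of the lattice $\Lambda=\ker\exp$, where $e_0$ translates $s$.

An instanton is \emph{toric} if this action extends isometrically from the end. It is \emph{non-degenerate} if $L$ is injective on $\cX$ for $G=T$. By Proposition \ref{p:Sch}, the Schwarzschild metric $g_S$ is non-degenerate.

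For $a\in\Z^m$ and an integer $Q\geq1$, the element
\begin{equation}\label{e:gen}
\exp\big((e_0+\textstyle\sum a_je_j)/Q\big)\quad\text{acts on $\E_\beta$ by}\quad(t,w)\mapsto(t+1/Q,\ e^{2\pi i(\beta+a)/Q}w).
\end{equation}
So the quotient by the group it generates is $\E_{(\beta+a)/Q}$, scaled by $1/Q$.

\subsection{Changing the twist}

Let $(M,g)$ be a toric $\AF_\beta$ instanton. On the end, $g$ is given in the coordinates $(t,w)$ by an expression that is independent of $t$ and invariant under rotations. The same expression defines a Ricci-flat metric on the end of $\E_{\beta'}$. On compact subsets of $S^1\times\C^m$ the two metrics differ by $O(|\beta'-\beta|)$.

Interpolating between them on a fixed annulus gives an invariant $\AF_{\beta'}$ metric $g[\beta']$ on $M$. Its Ricci tensor is $O(|\beta'-\beta|)$ and is supported in the annulus.

\begin{proposition}\label{p:open}
If $g$ is non-degenerate, then for $\beta'$ near $\beta$ there is a non-degenerate toric $\AF_{\beta'}$ instanton $g_{\beta'}=g[\beta']+O(|\beta'-\beta|\vr^{-1/4})$ on $M$.
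\end{proposition}
\begin{proof}
Apply Proposition \ref{p:perturb} with $\Pi=0$ and a fixed weight. As $\beta'\to\beta$, a blow-up limit is either flat or a nonzero element of the kernel on $(M,g)$. Both are impossible.
\end{proof}

\subsection{The surgery}

Let $O\subset M$ be a circle orbit with connected stabilizer. The stabilizer acts faithfully on the normal space, so it acts as the standard torus on $\C^m$. Let $e'_1,\dots,e'_m$ generate the rotations of the factors, and extend them to a basis $e'_0,\dots,e'_m$ of $\Lambda$.

\begin{proposition}\label{p:surgery}
Let $(M,g)$ be a simply connected non-degenerate toric $\AF_\beta$ instanton, and let $O$ be as above. There is an $\eta_0\in(0,\frac12)$ with the following property.

Let $|\beta'-\beta|_\infty<\eta_0$. Let $\Gamma\subset T$ be a subgroup of prime order $Q>1/\eta_0$ that acts freely on $M$. Suppose that each of
\[
\exp\big((e_0+\textstyle\sum a_je_j)/Q\big)\qquad\text{and}\qquad\exp\big((e'_0+\textstyle\sum a'_je'_j)/Q\big)
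\]
generates $\Gamma$, where $a,a'\in\Z^m$ and $|a'|_\infty<\eta_0Q$. Then there is a simply connected non-degenerate toric instanton $M'$ with twist $(\beta'+a)/Q$ and $b_2(M')=b_2(M)+1$. It has two circle orbits with distinct connected stabilizers.
\end{proposition}
\begin{proof}
It suffices to treat sequences along which $\beta'\to\beta$, $Q\to\infty$ and $a'/Q\to0$. We use the metrics $g_{\beta'}$ of Proposition \ref{p:open}.

The orbit $O$ is a component of the fixed set of its stabilizer, so it is a closed geodesic. Take Fermi coordinates $(t,w)$ on the universal cover of a tube of fixed radius around $O$. In these coordinates
\[
g_{\beta'}=dt^2+|dw|^2+O(|w|^2).
\]
The action of $T$ lifts to translations in $t$ and rotations of the factors of $\C^m$. In particular $\exp(se'_0)$ acts by $(t,w)\mapsto(t+\ell s,e^{2\pi i\omega s}w)$. Here $\ell>0$ and $\omega\in\R^m$ converge along the sequence. As in \eqref{e:gen}, the tube in $M/\Gamma$ is modelled on $\E_\alpha$ scaled by $\eps$, where
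\[
\eps=\ell/Q\to0,\qquad \alpha=(\omega+a')/Q\to0 .
\]

Remove the part $|w|<\sqrt\eps$ of this tube. Insert the corresponding part of $\R^2\times S^{2m-1}$, with the metric $\eps^2g_S[\alpha]$. Interpolate on $\sqrt\eps\leq|w|\leq2\sqrt\eps$, where both metrics equal $dt^2+|dw|^2+O(\eps)$. This gives a manifold $M'$ with a metric $\tilde g$ invariant under $T/\Gamma$.

Choose $\vr$ to be $\eps$ times a fixed weight on the Schwarzschild piece, $|w|$ on the neck, and a fixed weight elsewhere. The tensor $\vr^2\Ric(\tilde g)$ is $O(|\alpha|)$ on an annulus where $\vr$ is comparable to $\eps$. It is $O(\eps)$ on the gluing annulus, and it vanishes elsewhere. Hence $\Ric(\tilde g)=O(\eta\vr^{-9/4})$, with
\[
\eta\,\eps^{-1/4}=|\alpha|+\eps^{7/8}\to0 .
\]

We verify \eqref{e:linear} with $\Pi=0$, following Section \ref{ss:blowup}.
\begin{itemize}
\item If $\vr(x_i)/\eps_i$ is bounded, the limit is an invariant kernel element of $g_S$. It vanishes by Proposition \ref{p:Sch}.
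\item If $\vr(x_i)\to\infty$, or if $\eps_i\ll\vr(x_i)\ll1$, the limit is flat, with $k=2m$ and $S=\{0\}$.
\item If $\vr(x_i)$ has a positive finite limit, lift to $M$. The limit is a $T$-invariant solution of $Lh=0$ on $M\setminus O$. It extends across $O$ by Lemma \ref{l:flat}(2), and vanishes by non-degeneracy.
\end{itemize}
Proposition \ref{p:perturb} now gives a non-degenerate instanton. After rescaling, its twist is $(\beta'+a)/Q$ by \eqref{e:gen}.

The loop $O/\Gamma$ generates $\pi_1(M/\Gamma)=\Gamma$ and bounds a disc in $M'$. So $M'$ is simply connected. Since $\Gamma$ lies in a connected group, $M/\Gamma$ has the rational homology of $M$. Removing a circle of codimension at least 4 changes neither $H_1$ nor $H_2$. Attaching $D^2\times S^{2m-1}$ then raises $b_2$ by one, because $b_1=0$.

Finally, the $m\geq2$ coordinate circles in the inserted sphere $\{0\}\times S^{2m-1}$ have distinct connected stabilizers.
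\end{proof}

\section{Applications}\label{s:app}

\subsection{Every dimension}

\begin{proof}[Proof of Theorem \ref{t:main}]
Define a function on $\R_+^n$ by
\[
\mathcal W(l)=\sum_{0\leq i<j\leq n}\frac1{2(l_{i+1}+\dots+l_j)}+p\sum_{i=1}^n(n+1-i)\,l_i .
\]
It is proper and has positive definite Hessian, so it has a non-degenerate minimum $l^*$. From \eqref{e:force} we get
\[
\sum_{j=0}^nf_j=2b-(n+1)p,\qquad \sum_{j=i}^nf_j=-\frac{\p\mathcal W}{\p l_i}\quad(1\leq i\leq n).
\]
Hence the map $f=(f_0,\dots,f_n)$ has a non-degenerate zero at $b=(n+1)p/2$, $l=l^*$. Let $\mathcal P$ be a small closed ball around this point, so that $f$ has degree $\pm1$ on $\p\mathcal P$.

By Proposition \ref{p:force}, for all small $\beta$ the continuous map $(F_0,\dots,F_n)$ has the same degree. So it vanishes at a point of $\mathcal P$. There $\Pi h=0$, and by Proposition \ref{p:perturb} a multiple of $\tilde g+h$ is the required instanton.

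It remains to compute the topology. The labels \eqref{e:word} correspond to $2n+2$ connected oriented submanifolds of codimension 2. Their complement $M^\circ$ retracts onto a torus orbit, and their meridians are the labels. The labels generate $\Z^2$, so $X_n^D$ is simply connected. The orbit bounds a solid torus, so the sequence of the pair $(X_n^D,M^\circ)$ gives
\[
0\to H_2(X_n^D;\Z)\to\Z^{2n+2}\to\Z^2\to0 .
\]
Thus $b_2=2n$.

Fix a ray in $\R^{p+1}$. Over the last interval labelled $\mathfrak a$ lies a 2-sphere. Its neighbours have the labels $\mathfrak b$ and $\mathfrak c$, which form a lattice basis. So its normal bundle is the sum of a plane bundle of Euler number $\pm1$ and a trivial bundle. Hence $w_2\neq0$.
\end{proof}

\subsection{Odd dimensions}

We write $\mathbf e(x)=e^{2\pi ix}$ and use two classical facts; see \cite{IwK}.
\begin{itemize}
\item (Weil.) For a prime $Q$ and $(h,k)\not\equiv(0,0)$ modulo $Q$, we have $|\sum_{x\not\equiv0}\mathbf e((hx+kx^{-1})/Q)|\leq2\sqrt Q$.
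\item (Vinogradov, and the prime number theorem in progressions.) The average of $\mathbf e(Q\vartheta)$ over primes $Q\leq X$ converges as $X\to\infty$. The limit is $0$ if $\vartheta$ is irrational. It has modulus at most $1/\varphi(q)$ if $\vartheta$ has reduced denominator $q$.
\end{itemize}

A toric instanton has finitely many stabilizer subgroups. None of them is $T$, because $SO(2m+1)$ has rank $m$. So there is a finite set $\mathcal C$ of nonzero characters $\Lambda\to\Z$ with the following property. If $Q$ is prime, $\gamma\in\Lambda$, and
\begin{equation}\label{e:free}
\lambda(\gamma)\not\equiv0\pmod Q\qquad\text{for all }\lambda\in\mathcal C,
\end{equation}
then $\exp(\gamma/Q)$ generates a group that acts freely. We write $\gamma_a=e_0+\sum a_je_j$.

Let $\cU_n\subset\R^m/\Z^m$ be the set of twists of simply connected non-degenerate toric instantons with $b_2=n$ that have two circle orbits with distinct connected stabilizers. It is open by Proposition \ref{p:open}. The Schwarzschild metric shows that $0\in\cU_0$.

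\begin{proof}[Proof of Theorem \ref{t:main2}(1)]
It suffices to show that $\cU_n$ has full measure whenever $\cU_{n-1}$ is nonempty. Take an instanton $M$ with twist $\beta\in\cU_{n-1}$. One of its two distinguished orbits, say $O$, has a stabilizer different from the torus generated by $e_1,\dots,e_m$. Let $x_0$ be the first element of the basis dual to $(e_j)$, and let $x_1$ be the first element of the basis dual to $(e'_j)$. These two characters are linearly independent. Extend them to a rational basis $x_0,\dots,x_m$ of characters.

Let $Q$ be a large prime. For $a\in(\Z/Q)^m$ with $x_1(\gamma_a)\not\equiv0$, define $a'\in(\Z/Q)^m$ by
\[
x_1(\gamma_a)^{-1}\gamma_a\equiv e_0'+\textstyle\sum a'_je'_j\pmod Q .
\]
We claim that the points $(a/Q,a'/Q)$ equidistribute in $(\R/\Z)^{2m}$ as $Q\to\infty$.

Fix $(h,k)\in\Z^{2m}\setminus\{0\}$. We have $x_0(\gamma_a)=1$, and we may use $x_1,\dots,x_m$ as coordinates in place of $a$. Then, modulo $Q$,
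\[
h\cdot a+k\cdot a'\equiv\mathrm{const}+h_1'x_1+k_0'x_1^{-1}+\sum_{j\geq2}(h_j'+k_j'x_1^{-1})x_j .
\]
The coefficients are rational numbers independent of $Q$. They are not all zero. Indeed, if $h\neq0$ then $\sum h_je_j^*$ is not a multiple of $x_0$, and if $k\neq0$ then $\sum k_j(e'_j)^*$ is not a multiple of $x_1$.

If $(h'_j,k'_j)\neq0$ for some $j\geq2$, the sum over $x_j$ vanishes for all but at most one value of $x_1$. Otherwise Weil's bound applies to the sum over $x_1$. In both cases the Weyl sum is at most $2Q^{m-1/2}$, which proves the claim.

Condition \eqref{e:free} fails for at most $CQ^{m-1}$ values of $a$. Fix a cube $I\subset\R^m/\Z^m$. By the claim, Proposition \ref{p:surgery} applies to $((2\eta_0)^m|I|+o(1))Q^m$ values of $a$ with $a/Q\in I$. For each of them, $\cU_n$ contains the cube of side $2\eta_0/Q$ centred at $(\beta+a)/Q$. These small cubes are disjoint. Letting $Q\to\infty$ gives
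\[
|\cU_n\cap I|\geq(2\eta_0)^{2m}|I|.
\]
This holds for every $I$. By the Lebesgue density theorem, the complement of $\cU_n$ is a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}(2)]
By part (1) and Proposition \ref{p:open}, there is a simply connected $T$-manifold $M$ with $b_2=n$ that carries toric instantons $g_{\beta'}$ for all $\beta'$ in a small open cube $I$. Let $\mathcal C$ be its set of characters. Choose a real trigonometric polynomial
\[
P(\vartheta)=\sum_cP_c\,\mathbf e(c\cdot\vartheta)
\]
with $P_0>0$ that is at most zero outside $I+\Z^m$.

Let $\beta$ satisfy the hypothesis. If $c\neq0$ and $c\cdot\beta$ is rational with denominator $q$, then $q|c|>N_0$. So if $N_0$ is large in terms of $P$, the average of $P(Q\beta)$ over primes has a positive limit. Hence there are infinitely many primes $Q$ with
\[
Q\beta=\beta'+a,\qquad \beta'\in I,\quad a\in\Z^m .
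\]

Write $\lambda\in\mathcal C$ as $(c_0,c)\in\Z\times\Z^m$. Increasing $N_0$, we may assume that $|c|\leq N_0$ for all these characters. We have
\[
\lambda(\gamma_a)/Q=c\cdot\beta+(c_0-c\cdot\beta')/Q .
\]
For large $Q$ this is not an integer. If $c\neq0$, the reason is that $c\cdot\beta\notin\Z$. If $c=0$, the reason is that $c_0\neq0$.

So \eqref{e:free} holds, and the group $\Gamma$ generated by $\exp(\gamma_a/Q)$ acts freely. By \eqref{e:gen}, $(M/\Gamma,Q^2g_{\beta'})$ is an $\AF_\beta$ instanton. It has fundamental group $\Z/Q$ and $b_2=n$.
\end{proof}

\section{Discussion}\label{s:discussion}

The exact analogue of the theorem of Li and Sun would be the following statement, which we have not proved.

\begin{conjecture}
For all $D\geq5$, $n\geq1$ and $\beta\in(0,1)$, there is an $\AF_{(\beta,0,\dots,0)}$ instanton on $X_n^D$.
\end{conjecture}

Theorem \ref{t:main} confirms it for $\beta$ near $0$. It also confirms it for $\beta$ near $1$, since the models with twists $\beta$ and $1-\beta$ are isometric. The metrics have cohomogeneity two, so one may try to continue them in $\beta$. This would need a compactness theorem and a count of solutions, comparable to those developed in \cite{LS2} for compact toric Einstein 4-manifolds.

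The method of Theorem \ref{t:main2} does not reach even dimensions. There $\R^2\times S^{D-2}$ and $X_n^D$ have torus fixed points, so their quotients by subgroups of the torus are not smooth. In odd dimensions, we do not know whether the resonant twists in Theorem \ref{t:main2}(2) can be reduced to those with some $\beta_j\in\Z$.

\end{document}
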